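\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Norm}{\operatorname{N}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
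\newcommand{\area}{\operatorname{area}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Heil}{\Delta_{\mathrm H}}

\title[A symplectic construction for the Heilbronn problem]
      {A symplectic construction for the Heilbronn triangle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\ge3$ there are $n$ points in $[0,1]^2$, any three of which span a triangle of area
\[
        \gtrsim n^{-2+5/113}=n^{-1.9557\ldots}.
\]
The best previous gain over the exponent $2$ was $1/177022$.

The points are obtained by projecting part of a random symplectic lattice over a quintic number field. The gain comes from a finite field construction: a set on which five symplectic areas vanish simultaneously with probability $O(p^{-7})$, instead of the expected $p^{-5}$.
\end{abstract}

\maketitle

\section{Introduction}
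\label{sec:intro}

Place $n\ge3$ points in the unit square and look at the smallest triangle they span. The Heilbronn triangle problem is to make this triangle as large as possible, that is, to determine the order of magnitude of
\[
        \Heil(n):=\max_{x_1,\ldots,x_n\in[0,1]^2}\ \min_{i<j<k}\area(x_i,x_j,x_k).
\]

Cutting the square into vertical strips shows that $\Heil(n)\lesssim n^{-1}$. For a lower bound, Erd\H{o}s observed that a parabola modulo a prime $p$ gives $p$ points of a $p\times p$ grid with no three on a line, so that $\Heil(n)\gtrsim n^{-2}$; see the appendix of \cite{Roth1951}. One gets the same bound by choosing points at random and deleting a vertex from each small triangle. Heilbronn conjectured that $n^{-2}$ is the correct order. Koml\'os, Pintz and Szemer\'edi \cite{KPS1982} disproved this by showing that $\Heil(n)\gtrsim n^{-2}\log n$.

On the side of upper bounds, work beginning with Roth \cite{Roth1951} led to the exponent $8/7$ of Koml\'os, Pintz and Szemer\'edi \cite{KPS1981}, and then to the estimate
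\begin{equation}
\label{eq:CPZ}
        \Heil(n)\le n^{-7/6+o(1)}
\end{equation}
of Cohen, Pohoata and Zakharov \cite{CPZ2025}. They deduced \eqref{eq:CPZ} from a bound for the minimal distance problem, which concerns well separated incident point--line pairs. Pohoata \cite{Pohoata2026} then used totally real number fields to show that the exponent in their bound for that problem is sharp. His configurations do not give a lower bound for $\Heil$, but they suggest asking what number fields can do for the triangle problem itself.

The first polynomial improvement of the lower bound was found very recently by OpenAI \cite{OpenAI2026}, who proved that
\begin{equation}
\label{eq:eta}
        \Heil(n)\gtrsim n^{-2+\eta}
\end{equation}
for an extremely small absolute constant $\eta>0$. As reported in \cite[Section~1.3]{BG2026}, Niedbala Giraudin obtained \eqref{eq:eta} with $\eta=1/177022$, which corresponds to the exponent $1.999994\ldots$. This is the largest established value that we know of. (Some earlier preprints claim more; the gaps in their arguments are discussed in \cite[Section~1]{OpenAI2026}.)

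We give a different construction, which shows that \eqref{eq:eta} holds with $\eta=5/113>1/23$.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c>0$ such that, for every $n\ge3$, one can find points $x_1,\ldots,x_n\in[0,1]^2$ with
\[
        \area(x_i,x_j,x_k)\ge c\,n^{-2+5/113}\qquad(i<j<k).
\]
\end{theorem}

Together with \eqref{eq:CPZ}, this gives $n^{-1.956}\le\Heil(n)\le n^{-1.166}$ for all large $n$.

The gain comes from a statement about finite fields. For a commutative ring $R$, let $\omega$ be the standard symplectic form on $R^8$. Thus $\omega$ is alternating, $\omega(e_{2i-1},e_{2i})=1$ for $1\le i\le4$, and the four planes $Re_{2i-1}+Re_{2i}$ are mutually orthogonal. The \emph{symplectic area} of a triple in $R^8$ is
\begin{equation}
\label{eq:Omega}
        \Omega(x,y,z):=\omega(y-x,z-x)=\omega(x,y)+\omega(y,z)+\omega(z,x).
\end{equation}
We call the triple \emph{isotropic} if $\Omega(x,y,z)=0$. If $R$ is the product ring $\F_p^5$, then a uniformly random triple in $R^8$ is isotropic with probability $(1+o(1))p^{-5}$.

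\begin{theorem}
\label{thm:finite}
Let $p\ge5$ be prime and let $R=\F_p^5$. There is a set $\Sigma\subset R^8$ with $|\Sigma|=p^4(p-1)^4$ such that the proportion of isotropic triples in $\Sigma^3$ is $O(p^{-7})$.
\end{theorem}

There is no such set in the plane $R^2$. Indeed, if we fix $x$ and sort the points of a set among the $(p+1)^5$ directions through $x$, then Cauchy--Schwarz shows that at least a $(p+1)^{-5}$ proportion of all triples have determinant zero. The additional dimensions are therefore essential, and the proof of Theorem~\ref{thm:main} needs a way to make them available to a planar point set.

\medskip

\noindent\textbf{Overview}. Lattice points in the plane are useful for the Heilbronn problem because their triangle areas are either zero or bounded below. The same is true of symplectic areas in a lattice $g\Z^8$ with $g\in\Sp_8(\R)$. Now keep only those lattice points whose last six coordinates are small and whose first two coordinates are $O(X)$, and project them to the first two coordinates. For a typical $g$ there are about $X^2$ such points, as many as in an $X\times X$ grid. Twice the signed area of a projected triangle differs from the integer $\Omega(x,y,z)$ by at most a small constant. So it is enough to find a large subset with no isotropic triple, and random deletion gives one of size about $X$. This recovers the bound $n^{-2}$.

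To do better, we replace $\Z$ by the ring of integers $\OK$ of a totally real quintic field, and keep the points small in four of the five embeddings. This does not change any of the exponents above. However, if $p$ splits completely, then $\OK/p\OK=\F_p^5$, and we may now require the points to lie in the set $\Sigma$ modulo $p$. Isotropic triples then become rarer by a factor of $p^2$, and deletion leaves about $pX$ points instead of $X$. Triples that are collinear over $K$ have to be treated separately, and we make them rare by confining one embedding to a thin spherical shell. The densities of $\Sigma$ and of the shell determine how large $p$ can be in terms of $X$.

\begin{remark}
Several ingredients have earlier sources. From \cite{OpenAI2026} we take the idea that a finite field norm of odd degree can bias an alternating function away from zero, as well as the plan of imposing a randomly transformed congruence condition and then deleting the remaining bad triples. In \cite{OpenAI2026} the points are vectors in $\Z^3$, and the norm is expanded as a very long sum of $3\times3$ determinants which are stored in separate digits. We need no such expansion. The use of the norm of a real cyclotomic field to turn nonvanishing into a Euclidean lower bound, and the reduction at split primes, follow \cite{Pohoata2026}. The vectors $\chi(s)$ in Section~\ref{sec:finite} come from the Desarguesian partial ovoid of finite geometry \cite{Kantor1982,Pavese2026}, and the sphere goes back to Behrend \cite{Behrend1946}. Projections of lattice points in a window are known as cut-and-project sets; see \cite{RSW2024} for random ones defined over number fields. What is new here is the passage from symplectic areas to planar areas, and the set $\Sigma$.
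\end{remark}

\medskip

\noindent\textbf{Paper organization}. Section~\ref{sec:areas} relates symplectic and Euclidean areas. In Section~\ref{sec:finite} we construct $\Sigma$ and prove Theorem~\ref{thm:finite}. Section~\ref{sec:random} contains the estimates that we need for random lattices, and Section~\ref{sec:lift} combines these ingredients to prove Theorem~\ref{thm:main}. All constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute.

\section{Triangle areas from a symplectic form}
\label{sec:areas}

\subsection{The lattice}

Throughout the paper,
\[
        K:=\Q(\zeta_{11}+\zeta_{11}^{-1}),\qquad \zeta_{11}=e^{2\pi i/11}.
\]
This is a totally real cyclic field of degree $5$ and discriminant $11^4$. A prime $p\ne11$ splits completely in $K$ if $p\equiv\pm1\pmod{11}$, and is inert otherwise; see \cite[Chapters~2 and~3]{Washington1997}. The Minkowski bound $121\cdot5!/5^5$ is less than $5$, and $2$ and $3$ are inert. Hence $\OK$ is a principal ideal domain.

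Let $\sigma_1,\ldots,\sigma_5$ be the real embeddings of $K$, and put
\[
        V:=(\R^8)^5,\qquad G:=\Sp_8(\R)^5.
\]
We write $v_1,\ldots,v_5\in\R^8$ for the components of $v\in V$. The map $x\mapsto(\sigma_1(x),\ldots,\sigma_5(x))$ identifies $\OK^8$ with a lattice in $V$. The group $G$ acts on $V$ componentwise and preserves volume. A scalar $\alpha\in K$ acts on the $i$th component through $\sigma_i(\alpha)$, and this commutes with the action of $G$.

\subsection{Euclidean areas}

Fix parameters $X\ge1$ and $0<\delta\le1/32$, to be chosen later. Define
\[
        B:=\{v\in\R^8:|v|\le1/4\},\qquad
        S:=\{v\in B:|v|^2\ge1/16-\delta\},
\]
let $D:=\operatorname{diag}(X,X,1,1,1,1,1,1)$, and consider the window
\begin{equation}
\label{eq:window}
        W:=D(S)\times B\times B\times B\times B\subset V.
\end{equation}
Let $\pi:\R^8\to\R^2$ be the projection to the first two coordinates. For $v\in W$, set
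\[
        \phi(v):=X^{-1}\pi(v_1)+(\tfrac12,\tfrac12)\in[0,1]^2.
\]

\begin{proposition}
\label{prop:area}
Let $g\in G$ and $\xi\in V$, and write $x^*:=g(x+\xi)$ for $x\in\OK^8$. If $x^*,y^*,z^*\in W$ and $\Omega(x,y,z)\ne0$, then
\[
        \area\bigl(\phi(x^*),\phi(y^*),\phi(z^*)\bigr)\ge\frac{3}{8X^2}.
\]
\end{proposition}

\begin{proof}
Put $A:=\Omega(x,y,z)\in\OK$. Symplectic area is invariant under translations and symplectic maps, so $\sigma_i(A)=\Omega(x_i^*,y_i^*,z_i^*)$ for each $i$. Since $|\omega(u,w)|\le|u||w|$ and $B$ has diameter $1/2$, we have $|\sigma_i(A)|\le1/4$ for $2\le i\le5$. The norm of $A$ is a nonzero integer, and therefore $|\sigma_1(A)|\ge1$.

The last six coordinates of $y_1^*-x_1^*$ form a vector of length at most $1/2$, and the same holds for $z_1^*-x_1^*$. These coordinates thus contribute at most $1/4$ in absolute value to $\sigma_1(A)$. It follows that
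\[
        \bigl|\det\bigl(\pi(y_1^*-x_1^*),\pi(z_1^*-x_1^*)\bigr)\bigr|\ge\frac34,
\]
and it remains to divide by $2X^2$.
\end{proof}

\section{Sets with few isotropic triples}
\label{sec:finite}

In this section $p\ge5$ is prime and $R=\F_p^5$. We identify $R^8$ with $(\F_p^8)^5$ and write $x^{(1)},\ldots,x^{(5)}$ for the components of $x\in R^8$. A triple in $R^8$ is isotropic precisely when each of its five components is.

\subsection{The cubic norm identity}

Let $\Norm$ and $\Tr$, without subscripts, denote the norm and trace from $\F_{p^3}$ to $\F_p$, and put $s^\#:=s^{p+p^2}$. Expanding the product of the three conjugates of $s-s'$ gives
\begin{equation}
\label{eq:norm-identity}
        \Norm(s-s')=\Norm(s)-\Norm(s')+\Tr\bigl(s\,(s')^\#-s^\#s'\bigr).
\end{equation}
On the eight-dimensional space $\F_p\oplus\F_{p^3}\oplus\F_{p^3}\oplus\F_p$, the form
\[
        \bigl((r,b,c,t),(r',b',c',t')\bigr)\longmapsto tr'-rt'+\Tr(bc'-cb')
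\]
is alternating and nondegenerate. By choosing a symplectic basis, we identify this space with $(\F_p^8,\omega)$. For $a,s\in\F_{p^3}$ and $t\in\F_p$, define
\[
        \psi(a,t):=(1,a,a^\#,t),\qquad \chi(s):=\psi(s,\Norm(s)).
\]
By \eqref{eq:norm-identity},
\[
        \omega\bigl(\psi(a,t),\psi(a',t')\bigr)=\Norm(a-a')+(t-\Norm(a))-(t'-\Norm(a')).
\]
In particular,
\begin{equation}
\label{eq:chi}
        \omega\bigl(\chi(s),\chi(s')\bigr)=\Norm(s-s'),
\end{equation}
which vanishes only when $s=s'$. Summing around a triangle, we also get
\begin{equation}
\label{eq:psi}
        \Omega\bigl(\psi(a,t),\psi(a',t'),\psi(a'',t'')\bigr)=C(a,a',a''),
\end{equation}
where
\[
        C(a,a',a''):=\Norm(a-a')+\Norm(a'-a'')+\Norm(a''-a).
\]

\begin{observation}
\label{obs:lines}
Let $a,a',a''\in\F_{p^3}$ and $c,c',c''\in\F_p^\times$.
\begin{enumerate}
\item[(i)] If $c(a,1)+c'(a',1)+c''(a'',1)=0$, then either $a=a'=a''$ or $C(a,a',a'')\ne0$.
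\item[(ii)] If $c\psi(a,t)+c'\psi(a',t')+c''\psi(a'',t'')=0$ for some $t,t',t''$, then $a=a'=a''$.
\end{enumerate}
\end{observation}

\begin{proof}
The hypothesis of (ii) implies that of (i), so assume the latter. If two of $a,a',a''$ coincide, then all three do, because the coefficients are nonzero. Otherwise they are distinct points of an affine $\F_p$-line. We may then write $a'=a+d$ and $a''=a+rd$, with $d\ne0$ and $r\in\F_p\setminus\{0,1\}$, and we have $c'+c''r=0$. In this case
\begin{equation}
\label{eq:C-line}
        C(a,a',a'')=\bigl(-1+(1-r)^3+r^3\bigr)\Norm(d)=3r(r-1)\Norm(d)\ne0,
\end{equation}
which proves (i). For $\lambda\in\F_p$, the element $(a+\lambda d)^\#$ is a quadratic polynomial in $\lambda$ with leading coefficient $d^\#$. Hence, in the same case,
\[
        ca^\#+c'(a')^\#+c''(a'')^\#=(c'+c''r^2)d^\#=c''r(r-1)d^\#\ne0,
\]
which proves (ii).
\end{proof}

\subsection{The construction}

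Fix a basis of $\F_{p^3}$ over $\F_p$. For $\ell\in(\F_p^\times)^4$, let $a(\ell)\in\F_{p^3}$ be the element with coordinates $(\ell_1/\ell_4,\ell_2/\ell_4,\ell_3/\ell_4)$, so that $\ell=\ell_4\cdot(a(\ell),1)$. Define
\begin{equation}
\label{eq:Sigma}
        \Sigma:=\left\{\left(\frac{\chi(s)}{\ell_1},\frac{\chi(s)}{\ell_2},\frac{\chi(s)}{\ell_3},\frac{\chi(s)}{\ell_4},\psi(a(\ell),t)\right):
        s\in\F_{p^3},\ \ell\in(\F_p^\times)^4,\ t\in\F_p\right\}.
\end{equation}
For $j\le4$, the $j$th component determines $s$ and $\ell_j$, while the fifth determines $a(\ell)$ and $t$. In particular, $|\Sigma|=p^4(p-1)^4$.

We denote the parameters of three points $x,y,z\in\Sigma$ by $(s,\ell,t)$, $(s',\ell',t')$ and $(s'',\ell'',t'')$, and write $a,a',a''$ for $a(\ell),a(\ell'),a(\ell'')$. Multiply the symplectic area of the $j$th components by $\ell_j\ell_j'\ell_j''$, for $j\le 4$. By \eqref{eq:chi} and \eqref{eq:psi}, we find that $(x,y,z)$ is isotropic if and only if
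\begin{align}
        \Norm(s'-s'')\,\ell+\Norm(s''-s)\,\ell'+\Norm(s-s')\,\ell''&=0\qquad\text{in }\F_p^4,\label{eq:E1}\\
        C(a,a',a'')&=0.\label{eq:E2}
\end{align}
These equations work against each other. The first one typically puts $a,a',a''$ on a line, whereas the second one fails for any three distinct points of a line.

We will need Theorem~\ref{thm:finite} with extra weight on degenerate triples. Let $k(x,y,z)$ be the number of indices $j\in\{1,\ldots,5\}$ such that $x^{(j)}=y^{(j)}=z^{(j)}$.

\begin{proposition}
\label{prop:isotropic}
We have
\[
        \sum_{\substack{(x,y,z)\in\Sigma^3\\ \Omega(x,y,z)=0}}p^{k(x,y,z)}\lesssim p^{17}.
\]
\end{proposition}

Since $|\Sigma|^3\asymp p^{24}$, this implies Theorem~\ref{thm:finite}.

\begin{proof}
The parameters $t,t',t''$ do not occur in \eqref{eq:E1} or \eqref{eq:E2}, and the index $j=5$ can contribute to $k$ only if $t=t'=t''$. Summing over these parameters gives a factor of at most $p^3+p\cdot p\le2p^3$. Let $k'$ be the contribution of the indices $j\le4$ to $k$. It remains to show that the sum of $p^{k'}$ over all solutions $(s,s',s'',\ell,\ell',\ell'')$ of \eqref{eq:E1} and \eqref{eq:E2} is $O(p^{14})$. Note that $k'=0$ unless $s=s'=s''$.

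Suppose first that $s,s',s''$ are distinct. Then the three coefficients in \eqref{eq:E1} are nonzero, so Observation~\ref{obs:lines}(i) and \eqref{eq:E2} give $a=a'=a''$. There are at most $p^9$ choices for $(s,s',s'')$, at most $p^4$ for $\ell$, and at most $p$ for its multiple $\ell'$. After that, \eqref{eq:E1} determines $\ell''$. This case contributes at most $p^{14}$.

Suppose next that exactly two of $s,s',s''$ are equal, say $s=s'$. Then \eqref{eq:E1} becomes $\Norm(s-s'')(\ell-\ell')=0$, so $\ell=\ell'$. This case contributes at most $3\cdot p^6\cdot p^8=3p^{14}$.

Suppose finally that $s=s'=s''$, for which there are $p^3$ choices. Now $k'$ is the number of $j$ with $\ell_j=\ell_j'=\ell_j''$. A given value $k'\ge1$ is attained by $O(p^{12-2k'})$ triples $(\ell,\ell',\ell'')$, and their total weight is $O(p^{11})$. For $k'=0$ we use \eqref{eq:E2}. The function $C$ is a cubic polynomial in nine variables over $\F_p$, and it is nonzero by \eqref{eq:C-line}. It therefore has at most $3p^8$ zeros, each of which arises from at most $p^3$ triples $(\ell,\ell',\ell'')$. So this case also contributes $O(p^{14})$.
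\end{proof}

\subsection{Linear relations}

The next estimate will be used for triples that are collinear over $K$.

\begin{proposition}
\label{prop:relations}
Let $c,c',c''\in R$ generate the unit ideal and satisfy $c+c'+c''=0$. Suppose that each of them has at most $\kappa$ components equal to zero. Then the number of triples $(x,y,z)\in\Sigma^3$ with $cx+c'y+c''z=0$ is $O(p^{10+2\kappa})$.
\end{proposition}

\begin{proof}
In each component, at most one of the three coefficients vanishes. If one does, then the other two points agree in that component.

Suppose first that some coefficient, say $c''$, vanishes in at least four components. Then $\kappa\ge4$, and $x$ and $y$ agree in four components. Hence $x$ determines $s'$ and at least four of the five parameters $\ell_1',\ldots,\ell_4',t'$. The number of triples is at most $p|\Sigma|^2\le p^{17}\le p^{10+2\kappa}$.

Now suppose that every coefficient vanishes in at most three components. We claim that $s=s'=s''$. If there is a $j\le4$ at which no coefficient vanishes, this follows from Observation~\ref{obs:lines}(ii), applied to $\chi(s),\chi(s'),\chi(s'')$. Otherwise at least two different coefficients have a zero among the first four components. Then two different pairs among $s,s',s''$ are equal, which again proves the claim.

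In the same way, the fifth component shows that at least two of $a,a',a''$ are equal. At the cost of a factor of $3$, assume that $a=a'$. There are at most $p^8$ choices for $x$. There are then at most $p^2$ choices for $y$, since $s'=s$ and $\ell'$ is a multiple of $\ell$. Finally, $z^{(j)}$ is determined whenever the $j$th component of $c''$ is nonzero, so at most $\kappa$ of the parameters $\ell_1'',\ldots,\ell_4'',t''$ remain free. This gives at most $3p^{10+\kappa}$ triples.
\end{proof}

\section{Random symplectic lattices}
\label{sec:random}

\subsection{Mean values}

We rely on two classical results. The first is the theorem of Borel and Harish-Chandra \cite{BHC1962}. The second is Weil's unfolding formula \cite{Weil1946}; see also \cite[Chapter~I]{Raghunathan1972}.

\begin{fact}
\label{fact:unfold}
\leavevmode
\begin{enumerate}
\item[(i)] If $\mathbf H\subset\GL_m$ is a connected algebraic group over $\Q$ with no nontrivial character defined over $\Q$, then $\mathbf H(\Z)$ is a lattice in $\mathbf H(\R)$.
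\item[(ii)] Let $\Gamma$ be a lattice in a Lie group $G$, and let $H\subset G$ be a closed subgroup in which $\Gamma\cap H$ is a lattice. Then $G/H$ carries a nonzero $G$-invariant Radon measure $\mu$, unique up to scaling. With a suitable normalization, every Borel function $f\ge0$ on $G/H$ satisfies
\[
        \int_{G/\Gamma}\ \sum_{\gamma\in\Gamma/(\Gamma\cap H)}f(g\gamma H)\,dg=\int_{G/H}f\,d\mu.
\]
\end{enumerate}
\end{fact}

By (i) and restriction of scalars, $\Gamma:=\Sp_8(\OK)$ is a lattice in $G=\Sp_8(\R)^5$. From now on, $g$ is a random element of a fundamental domain for $G/\Gamma$, distributed according to normalized Haar measure.

Let $\mathcal C$ be the set of linearly independent pairs $(u,w)\in\R^8\times\R^8$ with $\omega(u,w)=0$. Define a measure $\nu_0$ on $\mathcal C$ by
\begin{equation}
\label{eq:nu}
        \int f\,d\nu_0:=\int_{\R^8}\frac1{|u|}\int_{\{w:\,\omega(u,w)=0\}}f(u,w)\,d\!\vol_7(w)\,du.
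\end{equation}
If $f$ is continuous and compactly supported in the open set of independent pairs, then \eqref{eq:nu} is the limit of $(2\eps)^{-1}\int_{|\omega(u,w)|<\eps}f\,du\,dw$ as $\eps\to0$. This shows that $\nu_0$ is invariant under $\Sp_8(\R)$. Now regard $(u,w)$ as an $8\times2$ matrix. Right multiplication by $M\in\GL_2(\R)$ scales volume by $|\det M|^8$ and scales $\omega(u,w)$ by $\det M$, so the same description gives
\begin{equation}
\label{eq:scaling}
        \int f\bigl((u,w)M\bigr)\,d\nu_0=|\det M|^{-7}\int f\,d\nu_0.
\end{equation}
Let $\nu:=\nu_0^{\otimes5}$, viewed as a measure on $V\times V$. For $M\in\GL_2(K)$, the identity \eqref{eq:scaling} holds for $\nu$ with the factor $|\Norm_{K/\Q}(\det M)|^{-7}$.

Let $\mathcal I$ be the set of pairs $(u,w)\in\OK^8\times\OK^8$ that are linearly independent over $K$ and satisfy $\omega(u,w)=0$. The following estimates are of a standard kind; compare \cite{KelmerYu} for symplectic lattices over $\Z$.

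\begin{proposition}
\label{prop:mean}
For all nonnegative Borel functions $f_1$ on $V$ and $f_2$ on $V\times V$,
\[
        \E\sum_{v\in\OK^8\setminus\{0\}}f_1(gv)\lesssim\int_Vf_1(v)\,dv,
        \qquad
        \E\sum_{(u,w)\in\mathcal I}f_2(gu,gw)\lesssim\int f_2\,d\nu.
\]
\end{proposition}

\begin{proof}
Call a nonzero vector, or a pair in $\mathcal I$, \emph{primitive} if it spans a direct summand of $\OK^8$. Since $\OK$ is a principal ideal domain and $\omega$ is unimodular, a primitive vector or pair extends to a symplectic basis. Hence the primitive vectors form the $\Gamma$-orbit of $e_1$, and the primitive pairs form the $\Gamma$-orbit of $(e_1,e_3)$.

The stabilizers of $e_1$ and of $(e_1,e_3)$ in $\Sp_8$ are semidirect products of a unipotent group with $\Sp_6$ and $\Sp_4$, respectively. They are connected and have no nontrivial characters, and the same is true of their restrictions of scalars to $\Q$. By Fact~\ref{fact:unfold}(i), both stabilizers in $G$ satisfy the hypothesis of Fact~\ref{fact:unfold}(ii). By Witt's theorem, the corresponding $G$-orbits are $(\R^8\setminus\{0\})^5$ and $\mathcal C^5$. Their invariant measures are Lebesgue measure and $\nu$. This proves both estimates for the sums over primitive elements.

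Choose one generator for each nonzero ideal of $\OK$. Every nonzero vector equals $mv$, where $v$ is primitive and $m$ is one of these generators. Applying the primitive estimate to $v\mapsto f_1(mv)$ and summing over $m$ costs the factor $\sum_m|\Norm_{K/\Q}(m)|^{-8}=\zeta_K(8)$. Similarly, by Hermite normal form, every pair in $\mathcal I$ equals
\[
        (u,w)\begin{pmatrix}m&r\\0&m'\end{pmatrix},
\]
where $(u,w)$ is primitive, $m$ and $m'$ are among the chosen generators, and $r$ lies in a fixed set of representatives modulo $m'$. By \eqref{eq:scaling}, summing over these matrices costs the factor $\zeta_K(7)\zeta_K(6)$. Both factors are finite.
\end{proof}

\subsection{Triples in the window}

We will apply Proposition~\ref{prop:mean} to the function
\[
        F(u,w):=\vol\{x\in W:x+u\in W,\ x+w\in W\}\qquad(u,w\in V).
\]
For distinct nonzero $\alpha,\beta\in\OK$, define the height
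\[
        \Ht(\alpha,\beta):=\prod_{i=1}^5m_i,
        \qquad
        m_i:=\max\bigl\{|\sigma_i(\alpha)|,|\sigma_i(\beta)|,|\sigma_i(\alpha-\beta)|\bigr\}.
\]
Note that
\begin{equation}
\label{eq:norm-height}
        1\le|\Norm_{K/\Q}(\gamma)|\le\Ht(\alpha,\beta)\qquad\text{for }\gamma\in\{\alpha,\beta,\alpha-\beta\}.
\end{equation}

\begin{proposition}
\label{prop:integrals}
We have $\vol(W)\asymp X^2\delta$ and
\begin{equation}
\label{eq:int-isotropic}
        \int F\,d\nu\lesssim X^4\delta^3.
\end{equation}
Moreover, for distinct nonzero $\alpha,\beta\in\OK$,
\begin{equation}
\label{eq:int-collinear}
        \int_VF(\alpha v,\beta v)\,dv\lesssim X^4\delta^{11/2}\,\Ht(\alpha,\beta)^{-9/2}.
\end{equation}
\end{proposition}

\begin{proof}
The first assertion holds because $\vol(S)\asymp\delta$. We will also use that every affine subspace of dimension $d\ge2$ meets $S$ in a set of $d$-dimensional volume $O(\delta)$. Indeed, a nonempty intersection is congruent to $\{v\in\R^d:\rho^2-\delta\le|v|^2\le\rho^2\}$ for some $\rho\le1/4$. Both integrals in the statement are products of five factors, one for each factor $U$ of $W$.

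We start with \eqref{eq:int-isotropic}. For a nonconstant affine function $\lambda$ on $\R^8$, write
\[
        \mu(U,\lambda):=|\nabla\lambda|^{-1}\vol_7(U\cap\{\lambda=0\}).
\]
By \eqref{eq:nu} and Fubini's theorem, the factor corresponding to $U$ is
\[
        \int_U\int_U\mu\bigl(U,\Omega(x,y,\cdot)\bigr)\,dy\,dx.
\]
When $U=B$, the integrand is $O(|y-x|^{-1})$, so the factor is $O(1)$. When $U=D(S)$, we replace $x,y$ by $Dx,Dy$ and use the change of variables formula $\mu(D(S),\lambda)=\det(D)\,\mu(S,\lambda\circ D)$. The first two coordinates of the gradient of $z\mapsto\Omega(Dx,Dy,Dz)$ form a vector of length $X^2|\pi(y-x)|$. The factor is therefore
\[
        \lesssim X^6\int_S\int_S\frac{\delta}{X^2|\pi(y-x)|}\,dy\,dx\lesssim X^4\delta^3.
\]
In the last step we used that each fiber of $\pi$ meets $S$ in volume $O(\delta)$, and that $|\cdot|^{-1}$ is locally integrable on $\R^2$. This proves \eqref{eq:int-isotropic}.

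The $i$th factor in \eqref{eq:int-collinear} is the volume of the set of $(x,v)\in\R^8\times\R^8$ such that $x$, $x+\sigma_i(\alpha)v$ and $x+\sigma_i(\beta)v$ all lie in $U$. The largest distance among the three real numbers $0,\sigma_i(\alpha),\sigma_i(\beta)$ is $m_i$. Write the smallest as $\tau_im_i$, where $0<\tau_i\le1/2$. Taking the two outer points $y,z$ as new variables, we see that the factor equals
\[
        m_i^{-8}\vol\{(y,z)\in U^2:(1-\tau_i)y+\tau_iz\in U\}.
\]
For $i\ge2$ this is $O(m_i^{-8})$. For $i=1$, the volume for $U=D(S)$ is $X^4$ times the volume for $U=S$. Put $\tau=\tau_1$. If $y$, $z$ and $(1-\tau)y+\tau z$ all lie in $S$, then the identity
\[
        \tau(1-\tau)|y-z|^2=(1-\tau)|y|^2+\tau|z|^2-|(1-\tau)y+\tau z|^2
\]
gives $|y-z|\le(2\delta/\tau)^{1/2}$. By polar coordinates, a ball of radius $\rho$ centered at a point of $S$ meets $S$ in volume $O(\delta\rho^7)$. Hence the first factor is
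\[
        \lesssim m_1^{-8}X^4\delta^2(\delta/\tau)^{7/2}.
\]
Finally, choose $\gamma\in\{\alpha,\beta,\alpha-\beta\}$ with $|\sigma_1(\gamma)|=\tau m_1$. Then $1\le|\Norm_{K/\Q}(\gamma)|\le\tau\Ht(\alpha,\beta)$, so $\tau^{-7/2}\le\Ht(\alpha,\beta)^{7/2}$. Multiplying the five factors proves \eqref{eq:int-collinear}.
\end{proof}

\section{Point sets without small triangles}
\label{sec:lift}

Let $p\equiv\pm1\pmod{11}$ be prime, and write $p\OK=\mathfrak p_1\cdots\mathfrak p_5$. We identify $\OK/p\OK$ with $R=\F_p^5$ and denote reduction modulo $p$ by a bar. In addition to $g$, choose the following objects uniformly at random, all independently:
\begin{itemize}
\item a vector $\xi$ in a fundamental domain for $V/\OK^8$;
\item an element $h\in\Sp_8(R)=\Sp_8(\F_p)^5$;
\item a vector $b\in R^8$.
\end{itemize}
With $W$ and $\Sigma$ as in \eqref{eq:window} and \eqref{eq:Sigma}, define the finite random set
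\[
        \mathcal P:=\{x\in\OK^8:\ g(x+\xi)\in W,\ \ h\bar x+b\in\Sigma\}.
\]
Let $Z$ be the number of ordered isotropic triples of distinct elements of $\mathcal P$.

\begin{proposition}
\label{prop:lift}
For all $X\ge1$ and $0<\delta\le1/32$,
\[
        \E|\mathcal P|\asymp p^{-32}X^2\delta,
        \qquad
        \E Z\lesssim p^{-98}X^4\delta^3+p^{-70}X^4\delta^{11/2}.
\]
\end{proposition}

\begin{proof}
Let $v_K$ be the covolume of $\OK^8$ in $V$, which is an absolute constant. Averaging over $b$ and $\xi$ gives $\E|\mathcal P|=p^{-40}|\Sigma|\vol(W)/v_K$, and the first assertion follows.

For $u,w\in\OK^8$, put
\[
        q(u,w):=\mathbb P\bigl(b,\ b+h\bar u,\ b+h\bar w\in\Sigma\bigr).
\]
For each fixed $x$, the vector $h\bar x+b$ is uniform and independent of $h$. Hence $q(u,w)$ is also the probability that $x$, $x+u$ and $x+w$ all satisfy the congruence condition in the definition of $\mathcal P$. Averaging over $\xi$, we obtain
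\begin{equation}
\label{eq:triple-count}
        \E\,\#\{x:\ x,\,x+u,\,x+w\in\mathcal P\}=v_K^{-1}\,q(u,w)\,\E F(gu,gw).
\end{equation}
Write $Z=Z_1+Z_2$, where $Z_1$ counts the triples whose differences $u,w$ are linearly independent over $K$, and $Z_2$ counts the others.

\smallskip
\noindent\emph{Independent differences.}
Define the \emph{type} of a pair $(u,w)\in R^8\times R^8$ with $\omega(u,w)=0$ to be its module of relations
\[
        L:=\{(c,c')\in R^2:cu+c'w=0\}=L_1\times\cdots\times L_5.
\]
Here $L_j$ is a subspace of $\F_p^2$, whose dimension we denote by $d_j\in\{0,1,2\}$. By Witt's theorem, the pairs of type $L$ form a single orbit of $\Sp_8(R)$. This orbit has size $\prod_jn_{d_j}$, where
\[
        n_0=(p^8-1)(p^7-p),\qquad n_1=p^8-1,\qquad n_2=1.
\]
Let $T_L$ be the number of isotropic triples $(x,y,z)\in\Sigma^3$ for which $(y-x,z-x)$ has type $L$. If $(u,w)\in\mathcal I$ and $(\bar u,\bar w)$ has type $L$, then $(h\bar u,h\bar w)$ is uniform on the orbit, so
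\begin{equation}
\label{eq:q-type}
        q(u,w)=\frac{T_L}{p^{40}\prod_jn_{d_j}}.
\end{equation}

We next account for the scarcity of such pairs $(u,w)$. The preimage of $L$ in $\OK^2$ is a free module of rank $2$ and index $p^{10-\sum_jd_j}$. Let $A_L$ be a matrix whose columns form a basis of it, and put $M_L:=pA_L^{-1}$. Then $|\Norm_{K/\Q}(\det M_L)|=p^{\sum_jd_j}$. If $(u,w)\in\mathcal I$ reduces to a pair of type $L$, then $p^{-1}(u,w)A_L$ has entries in $\OK$ and so belongs to $\mathcal I$. In other words, $(u,w)\in\mathcal IM_L$. Proposition~\ref{prop:mean}, together with \eqref{eq:scaling} and \eqref{eq:int-isotropic}, now gives
\begin{equation}
\label{eq:sum-type}
        \E\sum_{\substack{(u,w)\in\mathcal I\\ (\bar u,\bar w)\text{ of type }L}}F(gu,gw)\lesssim p^{-7\sum_jd_j}X^4\delta^3.
\end{equation}

The ratio $p^{-7d}/n_d$ is $\asymp p^{-15}$ for $d=0$ and $d=1$, and equals $p^{-14}$ for $d=2$. For a triple counted by $T_L$, the number of $j$ with $d_j=2$ is exactly $k(x,y,z)$. Combining \eqref{eq:triple-count}, \eqref{eq:q-type} and \eqref{eq:sum-type}, and summing over $L$, we conclude from Proposition~\ref{prop:isotropic} that
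\[
        \E Z_1\lesssim p^{-115}X^4\delta^3\sum_{\substack{(x,y,z)\in\Sigma^3\\ \Omega(x,y,z)=0}}p^{k(x,y,z)}
        \lesssim p^{-98}X^4\delta^3.
\]

\smallskip
\noindent\emph{Dependent differences.}
For each element of $K\setminus\{0,1\}$, fix one representation $\alpha/\beta$ with $\alpha,\beta\in\OK$ coprime, and let $\mathcal A$ be the set of these pairs $(\alpha,\beta)$. The differences of a triple counted by $Z_2$ are distinct, nonzero and proportional. They can therefore be written as $(u,w)=(\alpha v,\beta v)$ with $(\alpha,\beta)\in\mathcal A$ and $v\ne0$. Since $\alpha$ and $\beta$ are coprime, $v\in\OK^8$.

Fix $(\alpha,\beta)\in\mathcal A$ and write $H=\Ht(\alpha,\beta)$. Let $\kappa$ be the largest number of the primes $\mathfrak p_j$ that divide a single one of $\alpha$, $\beta$, $\alpha-\beta$. By \eqref{eq:norm-height}, $p^\kappa\le H$. Proposition~\ref{prop:relations} thus shows that the equation
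\begin{equation}
\label{eq:relation}
        (\bar\alpha-\bar\beta)x+\bar\beta y-\bar\alpha z=0
\end{equation}
has $O(p^{10}H^2)$ solutions in $\Sigma^3$.

Fix also $J\subset\{1,\ldots,5\}$, and consider those $v\ne0$ for which $\bar v^{(j)}=0$ exactly when $j\in J$. The pair $(b,h\bar v)$ is uniform on a set of size $\asymp p^{80-8|J|}$. It is determined by the triple $(b,\,b+\bar\alpha h\bar v,\,b+\bar\beta h\bar v)$, because $\alpha$ and $\beta$ are coprime, and this triple satisfies \eqref{eq:relation}. Hence
\[
        q(\alpha v,\beta v)\lesssim p^{-70+8|J|}H^2.
\]
All these vectors $v$ lie in $\varpi\OK^8$, where $\varpi$ generates the ideal $\prod_{j\in J}\mathfrak p_j$ of norm $p^{|J|}$. Applying Proposition~\ref{prop:mean} to the function $v\mapsto F(\alpha\varpi v,\beta\varpi v)$, and then using \eqref{eq:int-collinear}, we get
\[
        \E\sum_{v\in\varpi\OK^8\setminus\{0\}}F(\alpha gv,\beta gv)\lesssim p^{-8|J|}X^4\delta^{11/2}H^{-9/2}.
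\]
We insert the last two estimates in \eqref{eq:triple-count} and sum over $J$ and $(\alpha,\beta)$. This yields
\[
        \E Z_2\lesssim p^{-70}X^4\delta^{11/2}\sum_{(\alpha,\beta)\in\mathcal A}\Ht(\alpha,\beta)^{-5/2}.
\]

It remains to check that the series converges. Suppose that $\Ht(\alpha,\beta)\le T$, where $T\ge1$. By Dirichlet's unit theorem, we can multiply $\alpha$ and $\beta$ by a common unit so that the five numbers $m_i$ become comparable. All conjugates of $\alpha$ and $\beta$ are then $O(T^{1/5})$, and there are $O(T)$ elements of $\OK$ with this property. The ratio $\alpha/\beta$ is unchanged, so $\mathcal A$ contains $O(T^2)$ pairs of height at most $T$. Since $5/2>2$, a dyadic decomposition shows that the series converges.
\end{proof}

We now choose $X$ and $\delta$ so that the three terms in Proposition~\ref{prop:lift} are equal.

\begin{corollary}
\label{cor:balanced}
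There is an absolute constant $c_0>0$ with the following property. For every sufficiently large prime $p\equiv\pm1\pmod{11}$, there are at least $c_0p^{226/5}$ points in $[0,1]^2$, any three of which span a triangle of area at least $\frac38p^{-442/5}$.
\end{corollary}

\begin{proof}
Take $X=p^{221/5}$ and $\delta=p^{-56/5}$. Then
\[
        p^{-32}X^2\delta=p^{-98}X^4\delta^3=p^{-70}X^4\delta^{11/2}=p^{226/5}.
\]
By Proposition~\ref{prop:lift}, there are absolute constants $c_1,C_1>0$ with $\E|\mathcal P|\ge c_1p^{226/5}$ and $\E Z\le C_1p^{226/5}$. Fix $\eps\in(0,1]$ with $C_1\eps^2\le c_1/2$. Keep each element of $\mathcal P$ independently with probability $\eps$, and then delete one element from every surviving isotropic triple of distinct elements. The expected number of elements that remain is at least
\[
        \eps\,\E|\mathcal P|-\eps^3\,\E Z\ge\tfrac12c_1\eps\,p^{226/5}.
\]
Fix an outcome in which at least this many remain. By Proposition~\ref{prop:area}, any three of the corresponding points $\phi(g(x+\xi))\in[0,1]^2$ span a triangle of area at least $\frac38X^{-2}$. In particular, these points are distinct.
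\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $n\ge3$, let $p$ be the least prime to which Corollary~\ref{cor:balanced} applies and for which $c_0p^{226/5}\ge n$. The prime number theorem for the progression $1\bmod11$ gives $p\lesssim n^{5/226}$. Keeping any $n$ of the points from Corollary~\ref{cor:balanced}, we obtain
\[
        \Heil(n)\ge\tfrac38p^{-442/5}\gtrsim n^{-442/226}=n^{-2+5/113}.\qedhere
\]
\end{proof}

\section{Concluding remarks}
\label{sec:concluding}

We have no reason to think that the exponent in Theorem~\ref{thm:main} is sharp. In the other direction, Pohoata \cite{Pohoata2026} conjectured that $\Heil(n)\lesssim n^{-7/6-c}$ for some $c>0$, and our argument says nothing about this conjecture.

There are two places where the construction might be improved. The first is the shell, whose only purpose is to control the triples that are collinear over $K$. Without the second term in the bound for $\E Z$, one could take $\delta\asymp1$ and $X=p^{33}$, and the gain would be $1/17$ instead of $5/113$. That term cannot simply be ignored, since for these parameters a single residue class contains many three-term progressions. However, a denser substitute for the sphere could recover part of the difference.

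The second is the set $\Sigma$. The proof uses it only through its size and Propositions~\ref{prop:isotropic} and~\ref{prop:relations}, and Proposition~\ref{prop:area} holds in every even dimension and over every totally real field. Further progress may therefore come from the following problem in finite geometry.

\begin{question}
For which integers $m\ge1$ and $r\ge2$, and which real numbers $\gamma,\rho>0$, is there for every large prime $p$ a set of density $\gtrsim p^{-\rho}$ in the symplectic module $(\F_p^m)^{2r}$ whose proportion of isotropic triples is $O(p^{-m-\gamma})$? In particular, how large can $\gamma/\rho$ be?
\end{question}

Theorem~\ref{thm:finite} gives $m=5$, $r=4$, $\gamma=2$ and $\rho=32$.

\end{document}
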